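\documentclass[12pt,a4paper]{amsart}
\usepackage{geometry,amssymb}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\U{\mathcal U}
\def\Out{{\rm Out}}
\def\Aut{{\rm Aut}}
\def\GL{{\rm GL}}
\def\Fix{{\rm Fix}}
\def\IA{{\rm IA}}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem*{corA}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Maps $\Out(F_n)\to\Out(F_m)$ with infinite image]{Maps with infinite image between outer automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all homomorphisms $\Out(F_n)\to\Out(F_m)$ with infinite image when $n\ge10$ and $m<4^{n-2}$. Each of them is injective and is obtained by lifting to the mod $r$ homology cover of a graph, where $r\le3$ is coprime to $n-1$. In particular, for even $n\ge 10$ the least $m\neq n$ admitting a map with infinite image is exactly $2^n(n-1)+1$. We also prove two results that hold for every $m$: a map that is not induced by a cover is finite on twist subgroups, and a map that is finite on $\Aut(F_k)$, where $k$ is an absolute constant, has finite image. The last statement comes from a fixed point theorem for actions on Hadamard manifolds.
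\end{abstract}
\maketitle

\section{Introduction}

Superrigidity accounts for every homomorphism with infinite image between higher rank lattices, whether or not it is injective. One would like a comparable description of the maps $\Out(F_n)\to\Out(F_m)$.

Covering spaces provide examples. Let $H<F_n$ be a subgroup of finite index $d$, so that $H\cong F_m$ with $m=d(n-1)+1$. We say that $\phi\colon\Out(F_n)\to\Out(F_m)$ is {\em induced by $H$} if, for some identification of $F_m$ with $H$, every outer class contains an automorphism $\gamma$ with $\gamma(H)=H$ and $\phi([\gamma])=[\gamma|_H]$. Extending work of Bogopolski and Puga \cite{BP}, Bridson and Vogtmann \cite{BV} proved that the kernel $F_n'F_n^r$ of $F_n\to(\Z/r)^n$ induces a homomorphism if and only if $r$ is coprime to $n-1$. The method of Aramayona, Leininger and Souto \cite{ALS} gives further examples, of much larger rank.

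Bridson and Vogtmann asked {\em for which $m$ there is an embedding, and for which $m$ every map has finite image}; see also \cite[Question 20]{BVs}. They proved finiteness for $n>8$ and $n<m\le 2n-2$, and Kielak \cite{Ki} did so for $n\ge6$ and $n\ne m<\binom n2$. Our main theorem answers both questions in a range that extends exponentially far beyond the embedding given by $r=2$.

\begin{thmA}\label{A}
Suppose $n\ge10$ and $m<4^{n-2}$. A homomorphism $\Out(F_n)\to\Out(F_m)$ has infinite image if and only if it is induced by $F_n'F_n^r$ for some $r\in\{1,2,3\}$ coprime to $n-1$. In that case it is injective and $m=r^n(n-1)+1$.
\end{thmA}

Comparing $2^n(n-1)+1$ and $3^n(n-1)+1$ with $4^{n-2}$, we see that the construction of \cite{BV} is optimal for five residue classes of $n$ modulo $6$, even among maps that are not injective.

\begin{corA}
The least $m\ne n$ for which there is a homomorphism $\Out(F_n)\to\Out(F_m)$ with infinite image is $2^n(n-1)+1$ if $n\ge10$ is even, and is $3^n(n-1)+1$ if $n\ge21$ is odd and $3\nmid n-1$. If $n\ge10$ and $6\mid n-1$, it is at least $4^{n-2}$.
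\end{corA}

The proof has a geometric half and a linear half. The first imposes no restriction on $m$. Let $x_1,\dots,x_n$ be a basis of $F_n$.

\begin{thmA}\label{B}
Let $n\ge10$ and let $\phi\colon\Out(F_n)\to\Out(F_m)$ be a homomorphism. Either $\phi$ is induced by a subgroup of finite index, or it has finite image on the group of twists $x_n\mapsto wx_n$ with $w\in\langle x_1,\dots,x_6\rangle$.
\end{thmA}

The linear half (Proposition \ref{p:rep}) shows that in a representation of $\Aut(F_n)$ of dimension less than $4^{n-2}$, the automorphism $x_n\mapsto[x_1,x_2]x_n$ cannot have finite order greater than one. We use this twice. Applied to $H_1(F_m)$, it shows that the second alternative of Theorem \ref{B} forces the image to be finite. Applied to a permutation representation, it shows that the cover in the first alternative is abelian.

For $m\ge4^{n-2}$ our answer is incomplete: we cannot exclude a map with infinite image that satisfies the second alternative. Our last result shows that any such map would already be infinite on a subgroup of bounded rank.

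\begin{thmA}\label{C}
There is an integer $k$ with the following properties for all $n\ge k$.
\begin{enumerate}
\item If $\Aut(F_n)$ acts by isometries on a Hadamard manifold and the standard subgroup $\Aut(F_k)$ fixes a point, then so does $\Aut(F_n)$.
\item For every $m$, a homomorphism from $\Aut(F_n)$ to $\GL(m,\Z)$ or $\Out(F_m)$ has finite image if its restriction to $\Aut(F_k)$ does.
\end{enumerate}
\end{thmA}

Part (2) answers Question 12 of \cite{BVs} for these targets when $n>k$.

Several ideas come from earlier work. The conjugacy between a group of twists and a diagonal copy of it underlies the non-linearity theorem of Formanek and Procesi \cite{FP}. Lemma \ref{l:pg} adapts an argument of Bridson \cite{Br}. Free splittings were recognised from their groups of twists, in the case $m=n$, by Farb and Handel \cite{FH} and by Horbez and Wade \cite{HW}. The canonical free factor system in Section \ref{s:tree} is due to Guirardel and Horbez \cite{GH}. The proof of Theorem \ref{C} is a Garland-type argument, of the kind developed for non-linear targets by Wang \cite{Wa} and Izeki and Nayatani \cite{IN}. We rely on the Kolchin theorem of Bestvina, Feighn and Handel \cite{BFH2}, and on property (T) for $\Aut(F_n)$, $n\ge5$ \cite{KNO,KKN}. Three general lemmas about free groups are proved in the appendix.

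\section{Theorem \ref{B}: Covers and twists}

We write $F=F_n$ and $\F=F_m$, and assume $m\ge2$, since $\Out(F_1)$ is finite. We identify each of these groups with its group of inner automorphisms, and we also regard $\phi$ as defined on $\Aut(F)$.

\begin{lemma}\label{l:cover}
If $\phi$ is induced by $H$, then it is injective on $\Out(F)$. Moreover there is a subgroup $E<\Aut(F)$ with $EF=\Aut(F)$ and $E\cap F=H$.
\end{lemma}

\begin{proof}
Let $E$ consist of the $\gamma$ with $\gamma(H)=H$ and $\phi(\gamma)=[\gamma|_H]$. Then $EF=\Aut(F)$ and $H<E$. If $\gamma\in E$ and $\phi(\gamma)=1$, then $\gamma$ agrees on $H$ with conjugation by an element of $H$. Roots in $F$ are unique, so $\gamma\in H$. Both claims follow.
\end{proof}

Fix a basis of $F$. A {\em letter} is a basis element or the inverse of one. For a letter $h$, let $A_h$ be the span of the basis elements other than $h^{\pm1}$, and let
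$$\lambda_h\colon A_h\to\Aut(F)$$
be the homomorphism for which $\lambda_h(a)$ fixes $A_h$ pointwise and sends $h$ to $a^{-1}h$.

Suppose $B$ is spanned by part of the basis. The groups $\lambda_h(B)$ with $h\notin B$ commute with one another. If $\alpha\in\Aut(B)$ is extended by the identity, then
\begin{equation}\label{e:sym}
\alpha\lambda_h(b)\alpha^{-1}=\lambda_h(\alpha(b)).
\end{equation}

\begin{lemma}\label{l:conj}
Let $I$ be a non-empty set of letters outside $B$ that contains no inverse pair, and let $h\in I$. The homomorphism $b\mapsto\prod_{h'\in I}\lambda_{h'}(b)$ is conjugate in $\Aut(F)$ to $\lambda_h|_B$.
\end{lemma}

\begin{proof}
Replace each $h'\in I\smallsetminus\{h\}$ by $h^{-1}h'$. In the new basis, the product is $\lambda_h|_B$.
\end{proof}

\begin{lemma}\label{l:pg}
If $B$ has rank at most $n-3$, then every element of $\phi\big(\prod_{h\notin B}\lambda_h(B)\big)$ grows polynomially.
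\end{lemma}

\begin{proof}
We use the following facts from \cite[\S3]{BFH1}. An element $\psi\in\Out(\F)$ has a finite set of attracting laminations, which is permuted by its centralizer and is empty exactly when $\psi$ grows polynomially. The stabilizer of such a lamination $\Lambda$ admits a homomorphism ${\rm PF}_\Lambda$ to $\Z$. This is non-zero on $\chi$ exactly when $\Lambda$ is attracting for $\chi$ or $\chi^{-1}$.

Take basis elements $y_1,y_2,y_3$ outside $B$ and let $b\in B$. Put $z_i=\lambda_{y_i}(b)$ and $z=z_1z_2z_3$, and let $Z$ be the centralizer of $z$ in $\Aut(F)$. The automorphism $y_2\mapsto y_3y_1^{-1}y_2$ lies in $Z$ and conjugates $z_1$ to $z_1z_2$. Thus every homomorphism $Z\to\Z$ kills $z_2$. By symmetry it kills each $z_i$, and hence $z$.

If $\phi(z)$ had an attracting lamination $\Lambda$, then ${\rm PF}_\Lambda\circ\phi$ would be defined on a finite-index subgroup of $Z$ and non-zero on a power of $z$. Since $z$ is central, the transfer would give a homomorphism $Z\to\Z$ that does not kill $z$. So $\phi(z)$ grows polynomially, and by Lemma \ref{l:conj} so does every $\phi\lambda_h(b)$.

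Finally, suppose that a product of these commuting elements had an attracting lamination $\Lambda$. A power of each factor would lie in the kernel of ${\rm PF}_\Lambda$, and so would a power of the product, which is absurd.
\end{proof}

\section{Proof of Theorem \ref{B}: The tree of lifts}\label{s:tree}

In this section we attach a canonical free splitting of $\F$ to the image of a group of twists.

Let $B$ be free of finite rank at least $5$, and let $\Aut(B)$ act diagonally on $P=B^j$. We work with {\em germs} of homomorphisms out of $P$: they are defined on subgroups of finite index, and are identified if they agree on a smaller such subgroup. The symbol $P'$ denotes a subgroup of finite index that may shrink as we go. Since roots in $\F$ are unique, two representatives of a germ with values in $\F$ agree wherever both are defined.

Given $\mu\colon P'\to\Out(\F)$, let $\Xi$ be the group of pairs $(\alpha,\Psi)\in\Aut(B)\times\Aut(\F)$ with $\mu\circ\alpha=[\Psi]\mu[\Psi]^{-1}$. It contains $\F$. Call $\mu$ {\em admissible} if every element of its image grows polynomially and $\Xi$ projects to a subgroup of finite index in $\Aut(B)$.

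\subsection{Lifts and arrows}
A {\em lift} is a germ $s\colon P'\to\Aut(\F)$ covering $\mu$. Let $\Fix(s)<\F$ consist of the elements fixed by $s(P')$ for some $P'$. If $\theta\colon P'\to\Fix(s)$ is a homomorphism, then $\theta s\colon p\mapsto\theta(p)s(p)$ is another lift. When $\theta$ has non-abelian image, we draw an {\em arrow} from $s$ to $\theta s$ with {\em label} $\theta$.

This defines a graph $\mathcal T$ whose vertices are the lifts. The ends of a non-trivial path without backtracking differ by a non-empty reduced word in the labels. So by Lemma \ref{l:words}, $\mathcal T$ is a forest.

The group $\Xi$ acts on $\mathcal T$ by $s\mapsto\Psi(s\circ\alpha^{-1})\Psi^{-1}$, changing a label $\theta$ to $\Psi\circ\theta\circ\alpha^{-1}$. The stabilizer in $\F$ of a vertex $s$ is $\Fix(s)$. The stabilizer in $\F$ of an arrow centralizes the image of its label, so it is trivial.

We also view each lift as a subgroup of $\widehat P'=\{(p,\Psi):p\in P',\ [\Psi]=\mu(p)\}$, which acts on $\mathcal T$ by conjugation. A lift fixes its own vertex, and fixes every arrow that ends there.

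Let $T$ be the minimal subtree of an $\F$-invariant component of $\mathcal T$. It is preserved by some $\widehat P'$, and its vertex groups are free factors of $\F$, so they are finitely generated. Consequently:
\begin{equation}\label{e:fix}
\text{a lift that fixes a vertex $s$ of $T$ is $\theta s$ for a homomorphism $\theta\colon P'\to\Fix(s)$.}
\end{equation}

A {\em free splitting} is a minimal action of $\F$ on a simplicial tree, not a point, with trivial edge stabilizers. We call it {\em invariant} if the action extends to some $\widehat P'$. Each edge $e$ is then fixed by a unique lift $s_e$.

\begin{proposition}\label{p:tree}
If $\mu$ is admissible, then exactly one component of $\mathcal T$ is $\F$-invariant.
\end{proposition}

\begin{proof}
{\em Uniqueness.} Let $T$ and $T'$ be the minimal subtrees of two invariant components. If both are points, then both are the trivial lift. Otherwise we may assume that $T'$ contains an arrow, ending at $s'$ say. By Lemma \ref{l:elliptic}, $s'$ fixes a vertex $s$ of $T$, so $s'=\theta s$ by \eqref{e:fix}. If $\theta$ is trivial or has non-abelian image, the two components coincide.

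Suppose instead that $\theta(p)=c^{f(p)}$ with $c\ne1$ and $f\neq0$. For $g\in\F$, the lifts $g\cdot s$ and $s$ lie in the same component. Thus $W(p)=g\,s(p)(g)^{-1}$ is a word in labels, and so is the corresponding function $W'$ for $s'$. We have
$$W'(p)=gc^{f(p)}g^{-1}\,W(p)\,c^{-f(p)}.$$
The two words agree on $[P',P']$, so they are equal by Lemma \ref{l:words}. Hence $gcg^{-1}=W(p)cW(p)^{-1}$ whenever $f(p)\ne0$. In any given finite quotient of $\F$ we can make $W(p)$ trivial by replacing $p$ with a power. Therefore $gcg^{-1}=c$ for all $g$, a contradiction.

\smallskip
{\em Existence.} We induct on the rank of $\F$. If $\mu$ has finite image, then $\F$ fixes the trivial lift, so assume that the image is infinite. A finitely generated group of polynomially growing elements that acts trivially on $H_1(\F,\Z/3)$ preserves a free splitting \cite{BFH2}. Thus invariant splittings exist. Choose one, $S$, whose system of vertex groups $\mathcal F$ is minimal.

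Let $S'$ be any other invariant splitting. By Lemma \ref{l:elliptic} and \cite[Proposition 2.2]{GL}, $S$ has an invariant refinement whose vertex groups are elliptic in $S'$. By minimality, the groups in $\mathcal F$ are elliptic in $S'$. So $\mathcal F$ does not depend on the choice of $S$, and it is $\Xi$-invariant. It is non-empty because points of Outer space have finite stabilizers. After collapsing edges, we may assume that every vertex group $\F_v$ of $S$ is non-trivial.

Consider the pairs $(\F_v,s)$ in which the lift $s$ normalizes both $\F_v$ and some other vertex group. Such a lift fixes a segment issuing from $v$, so these are exactly the pairs $(\F_v,s_e)$ with $e$ incident at $v$. They form a $\Xi$-invariant set with finitely many $\F$-orbits. Hence the stabilizer $\Xi_{v,e}$ of each pair projects to a finite-index subgroup of $\Aut(B)$.

It is enough to show that, for each $v$, the lifts $s_e$ with $e$ incident at $v$ lie in one component of $\mathcal T$. For then all the $s_e$ lie in one component, and this is $\F$-invariant.

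{\bf Case 1: $\F_v$ is cyclic.} Then $\F_v<\Fix(s_e)$, so there are only finitely many of these lifts. Any two of them differ by a homomorphism $P'\to\F_v$. Its kernel is invariant under a finite-index subgroup of $\Aut(B)$, so it is trivial by Lemma \ref{l:rigid}(1), applied to each factor of $P$.

{\bf Case 2: $\F_v$ is not cyclic.} The restriction $\mu_v\colon P'\to\Out(\F_v)$ is admissible. By induction its forest has a unique $\F_v$-invariant component, with minimal subtree $T_v$ say. Each lift of $\mu_v$ extends uniquely to a lift of $\mu$ that normalizes $\F_v$, so we may regard $T_v$ as a subtree of $\mathcal T$. By uniqueness, $\Xi_{v,e}$ preserves $T_v$.

The length function for the action of $P'$ on $T_v$ through $s_e$ is therefore invariant under a finite-index subgroup of $\Aut(B)$. By Lemma \ref{l:rigid}(2) each factor of $P'$ is elliptic, and the factors commute, so $s_e$ fixes a vertex $s$ of $T_v$. Write $s_e=\theta s$. If $\theta$ has non-abelian image, then $s_e$ is adjacent to $T_v$.

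If $\theta$ has abelian image, then by Lemma \ref{l:words} $s$ is the only vertex of $T_v$ that agrees with $s_e$ on some $[P',P']$. So $\Xi_{v,e}$ fixes $s$ and preserves the kernel of $\theta$. Lemma \ref{l:rigid}(1) now gives $s_e=s$. In either case $s_e$ lies in the component that contains $T_v$.
\end{proof}

\subsection{Half-spaces}
Let $T_\mu$ be the minimal subtree of the invariant component, and let $\Theta(\mu)$ be the set of labels of its arrows. This set has finitely many $\F$-orbits and is preserved by $\Xi$. If it is empty, then $\mu$ has finite image. The image of a label fixes the source of its arrow and no other vertex of $T_\mu$, so each label occurs only once.

For the arrow labelled $\theta$, let $U(\theta)\subset\partial\F$ be the set of accumulation points of the $g\in\F$ that carry a base vertex to the far side of the arrow. This {\em half-space} is a non-empty proper clopen set, independent of the base vertex. Put $\U(\mu)=\{U(\theta):\theta\in\Theta(\mu)\}$.

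Two subsets of $\partial\F$ {\em cross} if all four intersections formed from them and their complements are non-empty. No two members of $\U(\mu)$ cross. Also, distinct labels give distinct half-spaces, because the source of every arrow has infinite stabilizer.

\begin{lemma}\label{l:restrict}
Let $\iota\colon B_1^{j_1}\to P$ be a homomorphism such that $\mu$ and $\mu\iota$ are both admissible. Suppose that for each $\theta\in\Theta(\mu)$, the germ $\theta\iota$ is trivial or has non-abelian image. Then $\Theta(\mu\iota)$ consists of the non-trivial germs $\theta\iota$, and
$$U(\eta)=\bigsqcup_{\theta\iota=\eta}U(\theta)\qquad\text{for }\eta\in\Theta(\mu\iota).$$
\end{lemma}

\begin{proof}
Restricting lifts gives an $\F$-equivariant map from $T_\mu$ to the invariant component for $\mu\iota$, and its image contains $T_{\mu\iota}$. An arrow is collapsed if $\theta\iota$ is trivial, and goes to an arrow labelled $\theta\iota$ otherwise.

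The arrows with $\theta\iota=\eta$ have a common source $s$, namely the vertex fixed by the image of $\eta$. There is at most one of them in each $\F$-orbit. They have a common image, and a vertex of $T_\mu$ maps beyond this image exactly when it lies beyond one of them. This proves the formula. The set $U(\eta)$ is non-empty and misses $\partial\,\Fix(s)$, so the image arrow lies in the minimal subtree.
\end{proof}

\section{Proof of Theorem \ref{B}: Building the cover}

From now on $n\ge10$. If $B<A_h$ is a free factor of rank $6$ or $7$, then $\mu_B=\phi\circ\lambda_h|_B$ is admissible, by \eqref{e:sym} and Lemma \ref{l:pg}.

\subsection{Independence of the free factor}

\begin{proposition}\label{p:indep}
The family $\U(\mu_B)$ is the same for all free factors $B<A_h$ of rank $6$.
\end{proposition}

\begin{proof}
Call two free factors of rank $6$ {\em adjacent} if they are spanned by different six-element subsets of a basis for a free factor of rank $7$. A Nielsen move alters just one basis element. So in a free group of rank at least $7$, any two free factors of rank $6$ are joined by a chain of adjacent ones. We may therefore fix a free factor $C<A_h$ of rank $7$ and consider only $B<C$.

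Let $\theta\in\Theta(\mu_C)$. The pairs $(\alpha,\Psi)$ with $\alpha\in\Aut(C)$ and $[\Psi]=\phi(\alpha)$ permute the finitely many $\F$-orbits of labels. So for all $\alpha$ in a finite-index subgroup of $\Aut(C)$,
\begin{equation}\label{e:equiv}
\theta\circ\alpha=\Psi\circ\theta\quad\text{for some $\Psi$ representing $\phi(\alpha)$.}
\end{equation}
By Lemma \ref{l:rigid}(1), the restriction of $\theta$ to a free factor of rank at least $5$ is trivial or has non-abelian image.

Write $C=B*\langle y\rangle$. For $b\in B$, let $\alpha_b$ fix $B$ and send $y$ to $yb$. Choose $q\geq1$ so that $\theta(y^q)$ is defined. For $b$ in a finite-index subgroup of $B$ we have
\begin{equation}\label{e:word}
\theta(\alpha_b(y^q))=\theta(y^q)\,\theta_{q-1}(b)\cdots\theta_1(b)\,\theta_0(b),\qquad \theta_i(b)=\theta(y^{-i}by^i).
\end{equation}

If $\theta(y^q)=1$, then the left side is trivial by \eqref{e:equiv}. The word in the $\theta_i$ is positive, so by Lemma \ref{l:words} every $\theta_i$ is trivial. In particular $\theta$ is trivial on $B$. It follows that if $\theta$ is trivial on one free factor of rank $6$, then it is trivial on the adjacent ones, and hence on all. Call $\theta$ {\em live} if this does not happen. A live label kills no power of a primitive element, so it has non-abelian image on every free factor of rank at least $5$.

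Now suppose that live labels $\theta$ and $\theta'$ agree on a free factor $B_0$ of rank $6$. Let $B$ be adjacent to $B_0$, and take for $y$ the basis element of $B_0$ that $B$ omits. Then $\alpha_b$ fixes the rank $5$ factor $B\cap B_0$ pointwise. The automorphisms $\Psi$ and $\Psi'$ that \eqref{e:equiv} provides for $\alpha_b$ lie in the same outer class, and both fix the non-abelian image of $\theta|_{B\cap B_0}$ pointwise. So $\Psi=\Psi'$.

Since $\theta(y^q)=\theta'(y^q)$, the left sides of \eqref{e:word} for $\theta$ and $\theta'$ agree. By Lemma \ref{l:words} the two words agree letter by letter, so $\theta=\theta'$ on $B$. Thus they agree on all free factors of rank $6$. Comparing $B$ with $gBg^{-1}$, we find that $\theta(g)^{-1}\theta'(g)$ centralizes a non-abelian group. Hence $\theta=\theta'$.

Lemma \ref{l:restrict} now shows that $\U(\mu_B)=\{U(\theta):\theta\text{ is live}\}$ for every $B<C$.
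\end{proof}

Given a basis and a letter $h$, let $V_h\subset\partial F$ be the set of infinite reduced words that begin with $h$. Let $\mathcal V$ be the collection of these sets, taken over all bases. It is closed under $\Aut(F)$, and under complements because $V_h^c=hV_{h^{-1}}$.

The set $V_h$ is a half-space in the Bass--Serre tree of the one-edge free splitting with vertex group $A_h$ and stable letter $h$. It determines $A_h$ and $hA_h$, and therefore $\lambda_h$. So we may write $\U(V_h)$ for the family in Proposition \ref{p:indep}. By construction,
\begin{equation}\label{e:nat}
\U(\gamma V)=\Phi\,\U(V)\quad\text{whenever $\gamma\in\Aut(F)$ and $[\Phi]=\phi(\gamma)$.}
\end{equation}
In particular $\U(gV)=\U(V)$ for $g\in F$, and all of these families have the same number $N$ of $\F$-orbits. If $N=0$, the second alternative of Theorem \ref{B} holds. {\em For the rest of this section we assume that $N>0$.}

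\subsection{Tripods}
Suppose $h'\ne h^{\pm1}$, and replace $h'$ by $k=h^{-1}h'$ in the basis. In the new basis, the set of words beginning with $h$ is the old $V_h\sqcup V_{h'}$, and the set of words beginning with $k$ is the old $h^{-1}V_{h'}$. The sets $V_x$ with $x\neq h^{\pm1},h'^{\pm1}$ are unchanged.

\begin{lemma}\label{l:merge}
Let $h$ and $h'$ be distinct letters of one basis.
\begin{enumerate}
\item The families $\U(V_h)$ and $\U(V_{h'})$ have no member in common, and no member of one crosses a member of the other.
\item If $h'\ne h^{-1}$, there is a bijection $U\mapsto U'$ from $\U(V_h)$ to $\U(V_{h'})$ such that $U\cap U'=\emptyset$ and $\U(V_h\sqcup V_{h'})=\{U\sqcup U'\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be spanned by six other basis elements, and apply Section \ref{s:tree} to the admissible map
$$\mu\colon B^2\to\Out(\F),\qquad\mu(b,b')=\phi(\lambda_h(b)\lambda_{h'}(b')).$$
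Non-abelian subgroups of $\F$ have trivial centralizer, so each label factors through one of the two projections to $B$. This divides the labels into two sets $\Theta$ and $\Theta'$, which we regard as sets of germs on $B$. Applying Lemma \ref{l:restrict} to the two factors, we see that $\U(\mu)$ is the disjoint union of $\U(V_h)$ and $\U(V_{h'})$. This proves (1).

The restriction of $\mu$ to the diagonal defines $\U(V_h\sqcup V_{h'})$, and by Lemma \ref{l:restrict} its set of labels is $\Theta\cup\Theta'$. Each of $\Theta$, $\Theta'$ and $\Theta\cup\Theta'$ has $N$ orbits. Hence $\Theta=\Theta'$, and (2) follows from the formula in that lemma.
\end{proof}

A {\em tripod} is a partition $\partial F=V_1\sqcup V_2\sqcup V_3$ in which $V_1=V_h$ and $V_2=V_{h'}$, for letters $h'\ne h^{\pm1}$ of some basis. The definition is symmetric in the three parts, since in the new basis above $V_2=hV_k$ and $V_3=hV_{h^{-1}}$.

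\begin{proposition}\label{p:tripod}
For each tripod, every $U_1\in\U(V_1)$ belongs to a partition $\partial\F=U_1\sqcup U_2\sqcup U_3$ with $U_i\in\U(V_i)$. Moreover $\U(V^c)=\{U^c:U\in\U(V)\}$ for all $V\in\mathcal V$.
\end{proposition}

\begin{proof}
By Lemma \ref{l:merge}(1), there are no crossings among the members of the six families $\U(V_i)$ and $\U(V_i^c)$. By Lemma \ref{l:merge}(2), there are $U_2\in\U(V_2)$ and $U_3\in\U(V_3)$ with $U_1\sqcup U_2\in\U(V_3^c)$ and $U_1\sqcup U_3\in\U(V_2^c)$. This gives two partitions of $U_1^c$ into non-empty parts,
$$U_2\sqcup(U_1\sqcup U_2)^c\qquad\text{and}\qquad U_3\sqcup(U_1\sqcup U_3)^c.$$
If they were different, at least three of the four intersections between their parts would be non-empty. Then a part of one would cross a part of the other, since $U_1\ne\emptyset$. So they coincide. Lemma \ref{l:merge}(1) gives $U_2\ne U_3$, and therefore $U_3=(U_1\sqcup U_2)^c$.

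As $U_1$ ranges over $\U(V_1)$, the set $U_3$ ranges over $\U(V_3)$ and $U_1\sqcup U_2$ ranges over $\U(V_3^c)$. This proves the second assertion.
\end{proof}

\subsection{The cover}
Let $G$ be the $1$-skeleton of the prism over an $(n-1)$-gon, and identify $\pi_1G$ with $F$. This graph is trivalent, and any two of its edges lie outside some maximal tree. Hence any two half-spaces of the universal cover $\widetilde G$ are translates of sets $V_h$ and $V_{h'}$ for a single basis, and the three half-spaces at a vertex form a tripod. Each oriented edge $\epsilon$ of $G$ thus determines a family $\U(\epsilon)$. These families are disjoint, and no two of their members cross.

Finitely many free splittings that do not cross have a common refinement (see \cite[Appendix A]{GL}). So there is a free splitting $\widehat T$ of $\F$ whose oriented edges correspond bijectively to the members of the families $\U(\epsilon)$.

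By Proposition \ref{p:tripod}, reversing an edge of $\widehat T$ corresponds to reversing $\epsilon$. By the same proposition, the initial vertex of each oriented edge has valence three, and its edges correspond to the three edges at a vertex of $G$. Thus $\widehat T\to G$ is a covering map, and $\F$ acts on $\widehat T$ faithfully and cocompactly by deck transformations.

Choose an isomorphism of coverings $\widehat T\cong\widetilde G$. It identifies $\F$ with a finite-index subgroup $H<F$, and $\partial\F$ with $\partial F$. With these identifications,
\begin{equation}\label{e:good}
\U(V)=\{gV:g\in F\}
\end{equation}
for every half-space $V$ of $\widetilde G$.

\begin{lemma}
Equation \eqref{e:good} holds for every $V\in\mathcal V$.
\end{lemma}

\begin{proof}
Call a basis {\em good} if \eqref{e:good} holds for all of its sets $V_h$. Collapsing a maximal tree of $G$ gives a good basis. It suffices to show that goodness survives the Nielsen move that replaces $h'$ by $h^{-1}h'$. In view of Proposition \ref{p:tripod}, only $V_h\sqcup V_{h'}$ needs attention.

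By Lemma \ref{l:merge}(2), the members of $\U(V_h\sqcup V_{h'})$ have the form $gV_h\sqcup g'V_{h'}$, and every $g\in F$ occurs. They cross no half-space of the old Cayley tree. This follows from Lemma \ref{l:merge}(1), applied to the new basis and to the one obtained by exchanging the roles of $h$ and $h'$. But if $g\ne g'$, then any edge between the vertices $g$ and $g'$ defines a half-space that crosses $gV_h\sqcup g'V_{h'}$. So $g=g'$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{B}.}
Let $\gamma\in\Aut(F)$, and let $\Phi\in\Aut(H)$ represent $\phi(\gamma)$. By \eqref{e:nat} and \eqref{e:good}, the homeomorphism $\gamma^{-1}\Phi$ of $\partial F$ permutes the translates of each $V_h$. It therefore comes from a label-preserving automorphism of the Cayley tree, that is, from an element $g\in F$. So the automorphism $\gamma g$ preserves $H$ and restricts to $\Phi$ on it. Thus $\phi$ is induced by $H$. \qed

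\section{Proof of Theorem \ref{A}}

Let $\tau=\lambda_{x_n}([x_1,x_2])$, and let $\IA_n$ be the kernel of $\Aut(F)\to\GL(n,\Z)$.

\begin{proposition}\label{p:rep}
Let $n\ge3$, and let $\pi\colon\Aut(F)\to\GL(M)$ be a complex representation of dimension less than $4^{n-2}$. If $\pi(\tau)$ has finite order, then $\pi(\tau)=1$.
\end{proposition}

\begin{proof}
Put $B=\langle x_1,x_2\rangle$, $w=[x_1,x_2]$ and $z_i=\pi\lambda_{x_i}(w)$ for $3\le i\le n$. By Lemma \ref{l:conj}, the product of any non-empty subset of the $z_i$ is conjugate to $\pi(\tau)$. Hence
$${\rm tr}\prod_{i=3}^n(1-z_i)=\dim M-{\rm tr}\,\pi(\tau).$$
Suppose $\pi(\tau)\ne1$. Since it has finite order, this trace is non-zero.

Restrict $\pi$ to the direct product of the $2(n-2)$ groups $\lambda_h(B)$ with $h\notin B$. Each composition factor is a tensor product $\bigotimes_h\sigma_h$ of irreducible representations of $B$. One of them must contribute to the trace, so it has $\sigma_{x_i}(w)\ne1$ for every $i\geq 3$.

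Let $J$ be the set of $i$ with $\sigma_{x_i^{-1}}(w)=1$. A representation that does not kill the commutator $w$ has dimension at least $2$. So our composition factor has dimension at least $2^{2(n-2)-|J|}$.

Inverting $x_i$ exchanges $\lambda_{x_i}$ with $\lambda_{x_i^{-1}}$. Doing this for each subset of $J$ produces $2^{|J|}$ composition factors of the same dimension. They are pairwise non-isomorphic, since they differ in the set of $h$ for which $\sigma_h(w)=1$. Thus $\dim M\ge4^{n-2}$.
\end{proof}

\begin{lemma}\label{l:IA}
Let $n\geq 3$. In any quotient of $\Aut(F)$ that kills $\tau$, the image of $\IA_n$ is abelian. It is generated by the elements $\kappa_{x,b}=\lambda_x(b)\lambda_{x^{-1}}(b)$, where $x\neq b$ are basis elements.
\end{lemma}

\begin{proof}
We work in the quotient. The twists by commutators of basis elements are all conjugate to $\tau$, so each group $\lambda_h(A_h)$ is abelian. By Magnus's theorem \cite{Ma}, $\IA_n$ is generated by these twists together with the partial conjugations $\kappa_{x,b}$. This gives the second assertion.

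The element $\kappa_{x,b}$ commutes with $\lambda_{x^{\pm1}}(A_x)$, since $\lambda_x(A_x)\lambda_{x^{-1}}(A_x)$ is an abelian group containing it. If $y$ is a third basis element, then $\kappa_{x,b}$ acts trivially on the abelianization of $A_y$, so by \eqref{e:sym} it also commutes with $\lambda_{y^{\pm1}}(A_y)$.

The automorphism $(x,y)\mapsto(y,x^{-1})$ is a product of Nielsen moves from these four groups, and it conjugates $\kappa_{x,b}$ to $\kappa_{y,b}$. Hence $\kappa_{x,b}$ does not depend on $x$. Any two of the generators can therefore be written with the same $x$, and so they commute.
\end{proof}

\noindent{\bf Proof of Theorem \ref{A}.}
A map induced by a subgroup is injective, by Lemma \ref{l:cover}. For the converse, we consider the two alternatives of Theorem \ref{B}.

Suppose first that $\phi$ is finite on the twists. Then $\phi(\tau)$ has finite order, so by Proposition \ref{p:rep} it acts trivially on $H_1(\F,\C)$. The kernel of $\Out(\F)\to\GL(m,\Z)$ is torsion-free \cite{BT}, so $\phi(\tau)=1$.

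By Lemma \ref{l:IA}, $\phi(\IA_n)$ is abelian and generated by finitely many elements of finite order, so it is finite. Let $\Gamma<\Aut(F)$ be the preimage of a torsion-free subgroup of finite index in $\Out(\F)$. Then $\phi|_\Gamma$ factors through a subgroup of finite index in $\GL(n,\Z)$. Every homomorphism from such a group to $\Out(\F)$ has finite image \cite{BF}. So $\phi$ has finite image.

Now suppose that $\phi$ is induced by a subgroup $H$ of index $d$, and let $E$ be as in Lemma \ref{l:cover}. The set $\Aut(F)/E$ has $d<4^{n-2}$ elements, and $F$ acts on it transitively with stabilizer $H$. We apply Proposition \ref{p:rep} to the permutation representation. By Lemma \ref{l:IA}, $\IA_n$ acts through an abelian group, and hence so does its subgroup $F$.

Thus $H$ contains $F'$. It is normalized by $EF=\Aut(F)$, so $H=F'F^r$ for some $r$, and $r^n=d<4^n$. Finally, $E/H$ splits the sequence
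$$1\to F/H\to\Aut(F)/H\to\Out(F)\to1.$$
By \cite[Theorem A]{BV}, this forces $r$ to be coprime to $n-1$. \qed

\section{Theorem \ref{C}: A fixed point theorem}

We need the following estimate of Kaluba, Kielak and Nowak \cite{KKN}. There is $c>0$ such that, for $j\ge6$, in any orthogonal representation of ${\rm SAut}(F_j)$ without non-zero invariant vectors, every $v$ is moved at least $c|v|/\sqrt j$ by some Nielsen transvection.

Write $\Gamma_a$ for the automorphism group of the free factor obtained by omitting $x_a$ from the basis, extended by fixing $x_a$.

\begin{lemma}\label{l:angle}
The following holds for all sufficiently large $j$. In an orthogonal representation of $\Aut(F_j)$ without non-zero invariant vectors, if $\Gamma_1$ fixes $v$ and $\Gamma_2$ fixes $w$, then $|\langle v,w\rangle|\le\frac14|v||w|$.
\end{lemma}

\begin{proof}
Since $\Gamma_1$ contains an element of determinant $-1$, the vector $v$ is orthogonal to the ${\rm SAut}(F_j)$-invariant vectors. For $i\neq2$, let $v_i$ be the image of $v$ under the transposition of $x_1$ and $x_i$, and let $\bar v$ be the average of these $j-1$ vectors. The transpositions fix $w$, so $\langle v,w\rangle=\langle\bar v,w\rangle$.

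The vector $v_i$ is fixed by $\Gamma_i$, so a Nielsen transvection moves at most two of the $v_i$. It therefore moves $\bar v$ by at most $4|v|/(j-1)$. Hence $|\bar v|\le4\sqrt j\,|v|/(c(j-1))$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{C}.}
Choose $k\geq 6$ so that Lemma \ref{l:angle} holds for all $j\ge k$. For (1), it suffices to show that if $j\ge k$ and $\Aut(F_j)$ fixes a point, then so does $\Aut(F_{j+1})$.

The subgroups $\Gamma_1,\Gamma_2,\Gamma_3$ of $\Aut(F_{j+1})$ generate it, and they are conjugate to $\Aut(F_j)$. Their fixed sets $X_1,X_2,X_3$ are thus non-empty complete totally geodesic submanifolds. On $X_1\times X_2\times X_3$, consider the smooth function
$$\mathcal E(p_1,p_2,p_3)=\sum_{a<b}d(p_a,p_b)^2.$$

Let $u_a$ and $u_a'$ be the tangent vectors at $p_a$ that exponentiate to the other two points. Let $\Pi_a$ be the orthogonal projection to the tangent space of $X_a$, which is the space of $\Gamma_a$-invariant vectors. The vector pointing to $p_b$ is fixed by the copy of $\Aut(F_{j-1})$ that omits $x_a$ and $x_b$. We apply Lemma \ref{l:angle} to the action of $\Gamma_a$ on the normal space of $X_a$, and obtain
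$$2\langle u_a,u_a'\rangle\le\tfrac12|\Pi_a(u_a+u_a')|^2+\tfrac14(|u_a|^2+|u_a'|^2).$$

Non-positive curvature implies that $|u_a-u_a'|$ is at most the length of the opposite side of the triangle. Summing over $a$, this gives $\sum_a2\langle u_a,u_a'\rangle\ge\mathcal E$. The components of $\nabla\mathcal E$ are $-2\Pi_a(u_a+u_a')$, so we conclude that
$$|\nabla\mathcal E|^2\ge4\mathcal E.$$
Along a downward gradient line, $\sqrt{\mathcal E}$ therefore decreases at least as fast as arc length increases. The line has finite length and converges to a zero of $\mathcal E$, which is a global fixed point.

For (2), apply (1) to the symmetric space $\GL(m,\mathbb R)/{\rm O}(m)$. The image in $\GL(m,\Z)$ is discrete and fixes a point, so it is finite. If the target is $\Out(F_m)$, it follows that a finite-index subgroup $\Gamma$ maps into the kernel of $\Out(F_m)\to\GL(m,\Z)$. This kernel is residually torsion-free nilpotent \cite{BL}, while $\Gamma$ has finite abelianization by property (T). So $\Gamma$ has trivial image. \qed

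\section{Appendix: Three lemmas on free groups}

\begin{lemma}\label{l:rigid}
Let $B$ be free of finite rank at least $5$, let $B'<B$ have finite index, and let $\Delta<\Aut(B)$ be a finite-index subgroup that preserves $B'$.
\begin{enumerate}
\item A homomorphism $f\colon B'\to\Z$ with $\Delta$-invariant kernel is zero.
\item An action of $B'$ on a simplicial tree with $\Delta$-invariant translation length function has a fixed point.
\end{enumerate}
\end{lemma}

\begin{proof}
We may pass to subgroups of finite index, so assume that $B'<\Delta$ as a group of inner automorphisms. The group $\Delta$ has property (T) \cite{KNO,KKN}. So it has finite abelianization, and it fixes a point in any tree on which it acts.

(1) We may assume that $f$ itself is invariant. Let $y_1,\dots,y_q$ be a basis of $B'$. For $\alpha\in\Delta$, specialize the Fox Jacobian of $\alpha|_{B'}$ by $g\mapsto t^{f(g)}$. Its determinant is a unit $\pm t^{\delta(\alpha)}$, and by the chain rule $\delta\colon\Delta\to\Z$ is a homomorphism. For conjugation by $g\in B'$, the entries are
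$$t^{f(g)}\delta_{ij}+(1-t^{f(y_i)})\,\partial g/\partial y_j,$$
and the determinant is $t^{(q-1)f(g)}$. Since $\delta=0$, we get $f=0$.

(2) Suppose there is no fixed point. Passing to finite index, we may assume that either the length function is $|f|$ for some non-zero $f\colon B'\to\Z$, or the action is irreducible. The first case contradicts (1). In the second, the length function determines the minimal subtree up to a unique equivariant isometry \cite{CM}. The action of $B'$ then extends to $\Delta$, which fixes a point, a contradiction.
\end{proof}

\begin{lemma}\label{l:words}
Let $\theta_1,\dots,\theta_\ell$ be homomorphisms from a group $K$ to $\F$ with non-abelian images, where $\ell\ge1$, and let $\epsilon_i=\pm1$. Suppose that the word $\theta_1^{\epsilon_1}\cdots\theta_\ell^{\epsilon_\ell}$ is reduced. Then $\theta_1(p)^{\epsilon_1}\cdots\theta_\ell(p)^{\epsilon_\ell}\ne1$ for some $p\in[K,K]$.
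\end{lemma}

\begin{proof}
On $[K,K]$, and on each of its finite-index subgroups, the $\theta_i$ still have non-abelian image, and distinct ones remain distinct. Embed $\F$ in ${\rm PSL}(2,\C)$. We may replace $K$ by a finite-index subgroup of $[K,K]$ whose image in ${\rm PSL}(2,\C)^\ell$ has connected Zariski closure.

Each $\theta_i$ has Zariski dense image. If $\theta_i\ne\theta_{i+1}$, then by Goursat's lemma the closure of the image of this pair is either ${\rm PSL}(2,\C)^2$ or the graph of a non-trivial inner automorphism. In neither case do the two coordinates always commute.

By irreducibility, there is $p$ such that every $\theta_i(p)$ is non-trivial, and $\theta_i(p)$ fails to commute with $\theta_{i+1}(p)$ whenever $\theta_i\ne\theta_{i+1}$. In a free group, if $g_1,\dots,g_r$ are non-trivial and consecutive terms do not commute, then $g_1^q\cdots g_r^q\ne1$ for large $q$ \cite{Ba}. So a large power of $p$ has the required property.
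\end{proof}

\begin{lemma}\label{l:elliptic}
Let $S$ and $S'$ be free splittings of $\F$. A group of automorphisms of $\F$ that preserves both of them and fixes an oriented edge $e$ of $S$ has a fixed point in $S'$.
\end{lemma}

\begin{proof}
The edge $e$ partitions $\partial\F$ into non-empty clopen sets $U^+$ and $U^-$. Let $Y^\pm\subset S'$ be the convex hull of the axes of those elements that are hyperbolic in $S'$ and have both boundary fixed points in $U^\pm$. These subtrees are non-empty and invariant.

Take a free cocompact $\F$-tree $T_0$ that collapses to $S$, and an equivariant Lipschitz map $T_0\to S'$. The subtrees $Y^\pm$ lie in the images of the two halves into which $e$ cuts $T_0$. By bounded cancellation \cite[\S2]{BFH2}, these images meet only within a bounded distance of the image of $e$. So either $Y^+\cap Y^-$, or the bridge between $Y^+$ and $Y^-$, is a non-empty bounded invariant set.
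\end{proof}

\end{document}
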